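# Unconditional convergence, with a rate, of the multiphase thresholding scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the thresholding scheme of Merriman, Bence and Osher, with any number of phases and the surface tensions of Esedoğlu and Otto, converges at an algebraic rate to every calibrated multiphase mean curvature flow. This covers smooth evolutions of planar networks with triple junctions and of double bubbles in three dimensions. Earlier multiphase convergence theorems assume that the discrete energies converge. Here energy convergence is part of the conclusion.

## 1. Introduction

### The scheme

Let $d,P\ge2$, and let $D$ be $\mathbb R^d$ or a flat torus. Functions on a torus are identified with periodic functions on $\mathbb R^d$. A *partition* is a measurable map $\chi:D\to\{e_1,\dots,e_P\}\subset\mathbb R^P$ with $\chi_1,\dots,\chi_{P-1}\in L^1(D)$. Its phases are $\Omega_i=\{\chi_i=1\}$.

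The surface tensions form a symmetric matrix $\sigma$ with zero diagonal. As in [14], we assume
$$
\sigma_{ij}<\sigma_{ik}+\sigma_{kj}\ \text{ for distinct }i,j,k,\qquad v\cdot\sigma v<0\ \text{ if } v\ne0,\ \textstyle\sum_iv_i=0. \tag{1.1}
$$
A partition of finite perimeter has interfaces $\Gamma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$ and energy
$$E(\chi)=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(\Gamma_{ij}).$$
In multiphase mean curvature flow, each interface moves by its mean curvature and the tensions balance at triple junctions.

Let $\gamma_r$ be the centered Gaussian density with covariance $r^2\mathrm{Id}$, and put $\gamma=\gamma_1$. For a time step $h$, set $\tau=\sqrt h$. The heat kernel at time $h$ is $G_h=\gamma_{\sqrt2\tau}$. The thresholding scheme [17, 3] is
$$
\varphi^n=\sigma\,G_h*\chi^n,\qquad \chi^{n+1}(x)=e_i\quad\text{for an $i$ that minimizes }\varphi^n_i(x). \tag{1.2}
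$$
Ties are broken in any measurable way. The scheme decreases the Esedoğlu–Otto energy $E_\tau$, where
$$
E_r(\chi)=\frac{\sqrt\pi}{2r}\int_D\chi\cdot\sigma\,(\gamma_{\sqrt2r}*\chi)\,dx .
$$

### Previous results

For two phases, Evans [4] and Barles and Georgelin [2] proved convergence using the comparison principle. The energies are known to converge for smooth flows (Swartz and Yip [19]) and for mean convex flows (Fuchs and Laux [9]). See [12] for a recent account.

For three or more phases there is no comparison principle. Esedoğlu and Otto [3] proved Γ-convergence of $E_r$. Laux and Otto [14, 15] and Laux and Lelmi [13] proved convergence to weak solutions, *assuming* that the time-integrated discrete energies converge to the time-integrated energy of the limit. Laux and Lelmi state the expectation that this assumption holds before singularities occur. To my knowledge, no unconditional convergence theorem for (1.2) was known for evolving networks with triple junctions, even for short times and equal tensions.

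Unconditional multiphase results do exist for Allen–Cahn systems with specially structured potentials, due to Fischer and Marveggio [8] and Laux and Takasao [16]. They do not apply to thresholding.

### New results

We use the calibrations of Fischer, Hensel, Laux and Simon [6].

**Definition.** Let $\bar\chi(t)$, $0\le t\le T$, be partitions into open sets $\bar\Omega_i(t)$ of finite perimeter. Assume $|\{\operatorname{dist}(\cdot,\partial\bar\Omega_i(0))<s\}|\le Cs$ for $0<s\le1$. Put
$$\rho_{ij}(x,t)=\min\{1,\operatorname{dist}(x,\bar\Gamma_{ij}(t))\}.$$
We call $\bar\chi$ a *calibrated flow* if there are bounded Lipschitz vector fields $\xi_1,\dots,\xi_P$ on $D\times[0,T]$, and a bounded continuous vector field $B$ that is uniformly Lipschitz in $x$, with the following properties. Here $\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij}$ and $(\nabla B)_{ab}=\partial_bB_a$.

- **(C1)** On $\bar\Gamma_{ij}(t)$, $\xi_{ij}$ is the unit normal pointing from phase $i$ to phase $j$. Everywhere, $|\xi_{ij}|\le1-c\rho_{ij}^2$ for some $c>0$.
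- **(C2)** $|\partial_t\xi_{ij}+(B\cdot\nabla)\xi_{ij}+(\nabla B)^{T}\xi_{ij}|\le C\rho_{ij}$ a.e.
- **(C3)** $|\xi_{ij}\cdot(\partial_t\xi_{ij}+(B\cdot\nabla)\xi_{ij})|\le C\rho_{ij}^2$ a.e.
- **(C4)** $|B\cdot\xi_{ij}+\operatorname{div}\xi_{ij}|\le C\rho_{ij}$ a.e.
- **(C5)** The flow $X_t$ of $B$ maps $\bar\Omega_i(0)$ onto $\bar\Omega_i(t)$.

We also allow inexact steps. For any sequence of partitions, define $\varphi^n$ as in (1.2) and put
$$
\lambda_n=\frac{\sqrt\pi}{\tau}\int_D\Big(\chi^{n+1}\cdot\varphi^n-\min_i\varphi_i^n\Big)dx\ \ge0 .
$$
This residual vanishes for the scheme (1.2).

**Theorem 1.** *Assume (1.1). There is $\beta=\beta(d,\sigma)>0$ such that, for every calibrated flow $\bar\chi$ on $[0,T]$, there are $C,h_0>0$ with the following property. Let $h\le h_0$ and $N=\lfloor T/h\rfloor$. Let $\chi^0,\dots,\chi^N$ be partitions with*
$$
\delta:=\|\chi^0-\bar\chi(0)\|_{L^1}+\big(E_\tau(\chi^0)-E(\bar\chi(0))\big)_++\sum_{n<N}\lambda_n\le1 .
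$$
*Then*
$$
\max_{n\le N}\Big(\|\chi^n-\bar\chi(nh)\|_{L^1}+\big|E_\tau(\chi^n)-E(\bar\chi(nh))\big|\Big)\le C\big(h^\beta+\sqrt\delta\big). \tag{1.3}
$$
*For the scheme (1.2) started from $\chi^0=\bar\chi(0)$, one has $\delta=0$.*

**Corollary 2.** *Let $\sigma_{ij}$ be the edge lengths of a nondegenerate Euclidean simplex. This includes equal tensions and, for $P=3$, all tensions satisfying the strict triangle inequality. Let $\bar\chi$ be one of the following on $[0,T]$:*

- *a smooth evolution of a regular network in $\mathbb R^2$, that is, a strong solution in the sense of [6];*
- *a regular double bubble in $\mathbb R^3$ smoothly evolving by mean curvature, in the sense of [10].*

*Then the scheme (1.2) started from $\bar\chi(0)$ satisfies (1.3) with right-hand side $Ch^\beta$.*

The theorem also covers a fully discrete scheme. Tile $D$ by cubes of side $\ell$. Initially, give each cube a phase that it meets in $\bar\chi(0)$. At each step, give each cube a phase that minimizes $\varphi^n_i$ at its center.

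**Corollary 3.** *For a calibrated flow, if $h$ and $\ell h^{-3/2}$ are small enough, this scheme satisfies (1.3) with right-hand side $C\big(h^\beta+(\ell h^{-3/2})^{1/2}\big)$.*

We do not claim that the exponent or the mesh condition is optimal. The results do not address times after the calibrated flow ends, when the continuum evolution need not be unique [6].

### Method

The guiding idea comes from the convergence proof of Feireisl, Petcu and She [5] for a compressible two-phase fluid model. They do not rule out a loss of energy in advance. They keep it as an energy defect $\mathfrak E$, show that $\mathfrak E$ dominates the defect in the equations, and remove both by a relative energy estimate against a strong solution.

We carry this out at fixed $h$. Our energy defect is the energy lost by passing to coarser scales:
$$
\mathfrak E_r=\sum_{k\ge0}2^{-k}\big(E_{2^kr}-E_{2^{k+1}r}\big)=E_r-\sum_{k\ge1}2^{-k}E_{2^kr}. \tag{1.4}
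$$
Sections 3 and 4 show that $\mathfrak E_r$ dominates the errors caused by a third phase near an interface. Section 5 shows that the relative energy dominates $\mathfrak E_r$, up to a power of $r$. Sections 6 and 7 close a Gronwall estimate. No expansion near a junction is needed.

In Sections 2–5, constants depend only on $d$ and $\sigma$ unless indicated.

## 2. Basic estimates

Fix a partition $\chi$ and a scale $r>0$. On vectors whose entries sum to zero,
$$\langle v,v'\rangle=-\tfrac12\,v\cdot\sigma v'$$
is an inner product. Its norm satisfies $|e_i-e_j|_\sigma^2=\sigma_{ij}$. Define
$$
u=\gamma_r*\chi,\qquad q(u)=\sum_{i<j}u_iu_j,\qquad w=\frac{\sqrt\pi}{2r}\,u\cdot\sigma u,\qquad M_{ab}=2\sqrt\pi\,r\,\langle\partial_au,\partial_bu\rangle .
$$
Then $E_r=\int_Dw$, and $w$ is comparable to $q(u)/r$.

Write $\sigma(x,y)=\chi(x)\cdot\sigma\chi(y)$, which is comparable to $|\chi(x)-\chi(y)|$. On $D\times\mathbb R^d$ consider the measure
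$$
d\nu=\frac{\sqrt\pi}{2r}\,\sigma(x,x+\sqrt2rz)\,\gamma(z)\,dx\,dz .
$$
It has mass $E_r$ and is invariant under $(x,z)\mapsto(x+\sqrt2rz,-z)$.

Let $\mathbb B_r$ be the ball of radius $r$. Let $b_r(x)$ be the fraction of $y\in\mathbb B_r$ for which $\chi(x)$ differs from both $\chi(x+y)$ and $\chi(x-y)$. Finally, let $\Phi$ be the standard normal distribution function and $I=\Phi'\circ\Phi^{-1}$, with $I(0)=I(1)=0$.

**Lemma 4.**

(a) $\int_Db_r\le Cr(E_r-E_{2r})$. *In particular, $E_{2r}\le E_r$ and $0\le\mathfrak E_r\le E_r$.*

(b) $\int e^{K|z|}d\nu\le C_KE_r$ *for every $K$.*

(c) $\|u-\chi\|_{L^1}+r\|\nabla u\|_{L^1}+\|q(u)\|_{L^1}\le CrE_r$.

(d) *If $\chi$ has finite perimeter, then $E_r(\chi)\le E(\chi)$.*

(e) *If $0\le f\le1$ and $s=\gamma_r*f$, then $r|\nabla s|\le I(s)$.*

The monotonicity in (a) and the bound (d) go back to [3], and (e) to Bakry and Ledoux [1].

*Proof.* Put $S(y)=\int_D\sigma(x,x+y)\,dx$. Then
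$$
E_r-E_{2r}=\frac{\sqrt\pi}{4r}\int\big(2S(y)-S(2y)\big)\gamma_{\sqrt2r}(y)\,dy,
$$
$$
2S(y)-S(2y)=\int_D\big[\sigma(x-y,x)+\sigma(x,x+y)-\sigma(x-y,x+y)\big]dx .
$$
By (1.1), the bracket is nonnegative. It is at least $c>0$ when the middle phase differs from both outer phases. Since $\gamma_{\sqrt2r}\ge cr^{-d}$ on $\mathbb B_r$, (a) follows.

For (b), use $e^{K|z|}\gamma(z)\le C_K\gamma_2(z)$ and $S(2y)\le2S(y)$.

For (c), note that $\gamma_r+r|\nabla\gamma_r|\le C\gamma_{\sqrt2r}$. Hence
$$|u-\chi|(x)+r|\nabla u|(x)\le C\int\gamma_{\sqrt2r}(y)\,\sigma(x,x+y)\,dy.$$
Integrate this, and use $q(u)\le Crw$.

For (d), restrict $\chi$ to lines parallel to $y$. On almost every such line, the triangle inequality bounds $\sigma(x,x+y)$ by the sum of the tensions of the jumps between $x$ and $x+y$. Thus $S(y)\le\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}|y\cdot n|\,d\mathcal H^{d-1}$, where $n$ is the unit normal. Now use $\int|z_1|\gamma\,dz=\sqrt{2/\pi}$.

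For (e), let $n$ be a unit vector. Then $r\,\partial_ns(x)=\int(z\cdot n)f(x+rz)\gamma(z)\,dz$. Among $[0,1]$-valued functions with Gaussian mean $s(x)$, this integral is maximized by the indicator of a half-space $\{z\cdot n>a\}$. The maximum is $I(s(x))$. ∎

## 3. The energy defect controls third phases

Define
$$
\tilde u_k(x)=\int(1+|z|)\gamma(z)\chi_k(x+rz)\,dz,\qquad
\theta=\min_{i\ne j}\sum_{k\notin\{i,j\}}\tilde u_k,\qquad
\Theta_r=\frac1r\int_D\theta .
$$
Note that $u_k+r|\nabla u_k|\le\tilde u_k$. The next estimate plays the role of the defect compatibility condition in [5].

**Proposition 5.** $\Theta_r\le C\,\mathfrak E_r$.

*Proof.* For $P=2$ we have $\theta=0$, so let $P\ge3$. By scaling, assume $r=1$. No constant below depends on the periods of $D$. Fix $x$ and put
$$
m_k(R)=|\Omega_k\cap\mathbb B_R(x)|,\qquad \Delta(x,R)=\int_{\mathbb B_R(x)}b_R .
$$
Choose a power of two $\Lambda$ with $(1+1/\Lambda)^d\le6/5$. Call phase $k$ *light at scale $R$* if it fills at most one third of $\mathbb B_{(\Lambda+1)R}(x)$. Among any three phases, at least one is light at a given scale.

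Suppose $k$ is light at scale $R$, and let $x'\in\Omega_k\cap\mathbb B_R(x)$. Then $\Omega_k$ fills at most $2/5$ of $\mathbb B_{\Lambda R}(x')$. So for at least $1/5$ of all $y\in\mathbb B_{\Lambda R}$, neither $x'+y$ nor $x'-y$ lies in $\Omega_k$. That is, $b_{\Lambda R}(x')\ge1/5$. Therefore
$$
m_k(R)\le5\,\Delta(x,\Lambda R)\qquad\text{if $k$ is light at scale }R. \tag{3.1}
$$

From now on $R$ ranges over $\{1,2,4,\dots\}$. Gaussian decay gives
$$
\tilde u_k(x)\le C\sum_RR^{-2d-3}m_k(R)\le CR_k^{-2d-2}m_k(R_k),
$$
where $R_k$ maximizes $R^{-2d-2}m_k(R)$. A maximizer exists because $m_k(R)\le CR^d$. Consider the three phases with the largest values $\tilde u_k(x)$. Each of them satisfies
$$
\theta(x)\le P\,\tilde u_k(x)\le CR_k^{-2d-2}m_k(R_k). \tag{3.2}
$$

If one of the three is light at its own scale $R_k$, then (3.1) gives
$$\theta(x)\le CR_k^{-2d-2}\Delta(x,\Lambda R_k).$$

Otherwise, all three satisfy $m_k((\Lambda+1)R_k)\ge|\mathbb B_1|/3$. Let $R_*$ be the largest of their scales. One of the three is light at scale $2\Lambda R_*$, so (3.1) yields $\Delta(x,2\Lambda^2R_*)\ge|\mathbb B_1|/15$. Apply (3.2) to a phase with $R_k=R_*$. This gives
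$$
\theta(x)\le CR_*^{-d-2}\le CR_*^{-d-2}\Delta(x,2\Lambda^2R_*).
$$

In both cases, $\theta(x)\le C\sum_RR^{-d-2}\Delta(x,R)$. By Lemma 4(a),
$$\int_D\Delta(x,R)\,dx=|\mathbb B_R|\int_Db_R\le CR^{d+1}(E_R-E_{2R}).$$
Hence $\int_D\theta\le C\sum_RR^{-1}(E_R-E_{2R})=C\mathfrak E_1$. ∎

## 4. Reduction to two phases at each point

We compose $u$ with nonlinear phase indicators, as is done for the Allen–Cahn equation in [7, 8]. Thresholding needs two of them, one adapted to the energy and one to the dissipation.

Put $g(s)=s(1-s)$. The function $I$ is concave and symmetric about $1/2$, and $I'=-\Phi^{-1}$. The standard Gaussian tail bounds give
$$
cg\le I\le Cg^{3/4},\qquad|I'|\le Cg^{-1/4}. \tag{4.1}
$$
Define
$$
\omega_0=\sqrt\pi\,\frac gI,\qquad\omega_1=2\sqrt\pi\,I,\qquad\Psi_a(s)=\int_0^s\omega_a\quad(a=0,1).
$$
Both $\omega_a$ are bounded and symmetric about $1/2$. Moreover $\Psi_a(1)=1$, because $\int_{\mathbb R}\Phi(1-\Phi)=1/\sqrt\pi$ and $\int_{\mathbb R}(\Phi')^2=1/(2\sqrt\pi)$.

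On $(0,\frac12]$, both $I(s)$ and $s/I(s)$ are increasing. Consequently,
$$
\omega_a(s)\le C_K\,\omega_a(s')\qquad\text{if }0<s'\le\tfrac12\text{ and }g(s)\le Ks'. \tag{4.2}
$$

### The indicators

For the moment, let $u$ be a point of the simplex $\operatorname{conv}\{e_1,\dots,e_P\}$. If $u_m$ is its largest coordinate, then
$$
(1-u_m)/P\le q(u)\le1-u_m,\qquad q(u)<\tfrac12. \tag{4.3}
$$
So $q$ is comparable to the distance from the set of vertices.

The coordinate of the orthogonal projection of $u$ onto the edge $[e_j,e_i]$ is
$$
s_{ij}(u)=\frac{\langle u-e_j,e_i-e_j\rangle}{\sigma_{ij}} .
$$
Since $s_{ij}(e_k)=(\sigma_{ij}+\sigma_{jk}-\sigma_{ik})/(2\sigma_{ij})\in[0,1]$, we have
$$u_i\le s_{ij}(u)\le1-u_j. \tag{4.4}$$

Let $c_0=P^{-2}$. Choose a smooth function $\eta$ that vanishes on $(-\infty,c_0]$ and is positive on $(c_0,\infty)$. Away from the vertices, set
$$
\eta_{ij}=\frac{\eta(u_iu_j/q)}{\sum_{k<l}\eta(u_ku_l/q)},\qquad
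A^{(a)}_{ij}=\Psi_a(s_{ij})\,e_i+(1-\Psi_a(s_{ij}))\,e_j,\qquad
\psi^{(a)}=\sum_{i<j}\eta_{ij}A^{(a)}_{ij}.
$$
The denominator is bounded below, since some ratio $u_ku_l/q$ is at least $2c_0$. At the vertices, put $\psi^{(a)}(e_k)=e_k$. Then $\psi^{(a)}$ maps the simplex to itself. We write $\partial$ for derivatives along the simplex.

**Lemma 6.** *We have $|\psi^{(a)}(u)-u|\le Cq$ and $|\partial\psi^{(a)}|\le C\omega_a(q)$. The map $\psi^{(1)}$ is of class $C^{1,3/4}$ on the simplex.*

*Proof.* The quotient rule gives $|\partial^k\eta_{ij}|\le Cq^{-k}$ for $k\le2$. Let $u_m$ be the largest coordinate of $u$. We claim that on the support of $\eta_{ij}$,
$$
c_0q\le g(s_{ij})\le Cq,\qquad|A^{(a)}_{ij}-e_m|\le Cq\,\omega_a(q). \tag{4.5}
$$
The lower bound follows from $g(s_{ij})\ge u_iu_j\ge c_0q$. If $m=j$, then $s_{ij}\le Pq$ by (4.3) and (4.4), and the upper bounds follow using (4.2). The case $m=i$ is symmetric. If $m\notin\{i,j\}$, then $c_0q\le u_iu_j\le P^2q^2$. So $q$ is bounded below and the upper bounds are trivial.

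By (4.1), (4.2) and (4.5), on the same set,
$$|\partial A^{(a)}_{ij}|\le C\omega_a(q),\qquad|\partial^2A^{(1)}_{ij}|\le Cq^{-1/4}.$$
Now use $\psi^{(a)}-e_m=\sum\eta_{ij}(A^{(a)}_{ij}-e_m)$, its derivatives, and $|u-e_m|\le Cq$. This gives the first two claims, and also
$$|\partial^2\psi^{(1)}|\le C\big(\omega_1(q)/q+q^{-1/4}\big)\le Cq^{-1/4}.$$
The integral of $q^{-1/4}$ along a segment of length $l$ is at most $Cl^{3/4}$. This proves the last claim. ∎

Return to $u=\gamma_r*\chi$. Either $\chi$ is constant, or $u$ never takes a vertex value. Lemmas 4(c) and 6 give
$$
\|\psi^{(a)}(u)-\chi\|_{L^1}\le CrE_r,\qquad\|\nabla\psi^{(a)}(u)\|_{L^1}\le CE_r. \tag{4.6}
$$
Here and below, $\nabla\psi^{(a)}(u)$ is the spatial gradient of the composition.

### The active pair

Call $x$ *good* if $\theta(x)<c_0q(u(x))$, and *bad* otherwise. At a good point, let $i<j$ be a pair attaining the minimum in the definition of $\theta(x)$. Every other pair satisfies $u_ku_l\le\theta<c_0q$. So $\eta_{ij}\equiv1$ near $u(x)$, and the pair is unique. We call it the *active pair*, and put
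$$
s=s_{ij}(u),\qquad p=-\frac{r\nabla s}{I(s)},\qquad w_a=\frac{\sigma_{ij}\,\omega_a(s)I(s)}r .
$$
At bad points, take $(i,j)=(1,2)$, $p=0$ and $w_0=w_1=0$.

Since $s_{ij}$ is affine, $s=\gamma_r*s_{ij}(\chi)$. So Lemma 4(e), (4.1) and (4.5) give
$$
|p|\le1,\qquad 0\le w_1\le Cw_0,\qquad w_0\le Cw. \tag{4.7}
$$

In any expression containing $w_0$ or $w_1$, the indices $i,j$ denote the active pair at $x$. For numbers or vectors $Z_1,\dots,Z_P$ we write $Z_{ij}=(Z_i-Z_j)/\sigma_{ij}$, as we did for $\xi$.

**Lemma 7.** *At every point, for all $Z_1,\dots,Z_P\in\mathbb R^d$,*
$$
w=w_0+O(\theta/r),\qquad M=w_1\,p\otimes p+O(\theta/r), \tag{4.8}
$$
$$
\sum_kZ_k\cdot\nabla\psi_k^{(a)}(u)=-w_a\,Z_{ij}\cdot p+O(|Z|\theta/r). \tag{4.9}
$$
*For all $f,v\in\mathbb R^P$ with $\sum_kv_k=0$,*
$$
\big|f\cdot\partial\psi^{(1)}(u)v\big|\le\frac{\sqrt\pi}r|v|_\sigma^2+\frac{r^2}2w_1f_{ij}^2+Cr|f|^2\theta. \tag{4.10}
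$$

*Proof.* By Lemma 4(e), (4.2) and (4.3), we have $r|\nabla u|\le CI(q)$. Lemma 6 and (4.1) then give
$$
rw+r|M|+r|\nabla\psi^{(a)}(u)|+|\partial\psi^{(1)}(u)|^2\le Cq .
$$
At a bad point $q\le\theta/c_0$. So (4.8) and (4.9) hold there, and (4.10) follows from Young's inequality.

At a good point, $u-(se_i+(1-s)e_j)$ is a linear function of $(u_k)_{k\ne i,j}$. It is therefore $O(\theta)$, and its gradient is $O(\theta/r)$. Hence
$$w=\frac{\sqrt\pi}r\sigma_{ij}\,g(s)+O(\theta/r),\qquad M=2\sqrt\pi\,r\,\sigma_{ij}\nabla s\otimes\nabla s+O(\theta/r),$$
which is (4.8). Near $u(x)$ we have $\psi^{(a)}=A^{(a)}_{ij}$. This gives (4.9) with no error term. It also gives
$$
\big|f\cdot\partial\psi^{(1)}(u)v\big|=2\sqrt\pi\,I(s)\,|f_{ij}|\,|\langle v,e_i-e_j\rangle|\le\frac{\sqrt\pi}r|v|_\sigma^2+\sqrt\pi\,r\,\sigma_{ij}I(s)^2f_{ij}^2 .
$$
The last term equals $\frac{r^2}2w_1f_{ij}^2$. ∎

## 5. The relative energy controls the defect

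Let $\xi_1,\dots,\xi_P$ be Lipschitz vector fields on $D$ with $\xi_P=0$ and $|\xi_k-\xi_l|\le\sigma_{kl}$ for all $k,l$. Put
$$
K=1+\max_k\|\operatorname{div}\xi_k\|_\infty,\qquad L=\sum_k\int_D\chi_k\operatorname{div}\xi_k,\qquad\mathcal T_r=\int_Dw_0\,(1-\xi_{ij}\cdot p)\ \ge0 .
$$
The relative energy $E_r-L$ can be negative. We show that it is coercive up to a power of $r$, by a variant of Widman's hole-filling argument [20].

**Proposition 8.** *There are $\alpha\in(0,\frac12]$ and $C_0$, depending only on $d$ and $\sigma$, such that for every partition and every $r\le1$,*
$$
\mathfrak E_r+\Theta_r+\mathcal T_r\le C_0\big(E_r-L+C_0Kr^\alpha E_r\big).
$$

*Proof.* At any scale $r>0$, Lemma 7 gives
$$w+\sum_k\xi_k\cdot\nabla\psi^{(0)}_k(u)=w_0(1-\xi_{ij}\cdot p)+O(\theta/r).$$
The implied constant depends only on $d$ and $\sigma$, since $|\xi_k|\le\sigma_{kP}$. Integrate by parts, and use (4.6) and Proposition 5. We obtain
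$$
0\le\mathcal T_r\le E_r-L+C_1\mathfrak E_r+CKrE_r\qquad\text{for all }r>0. \tag{5.1}
$$

Fix $r\le1$ and let $F_k=(L-E_{2^kr})_+$. Since $\mathfrak E_r\le E_r$, (5.1) gives $L\le CKE_r$. Thus
$$F_k\le CKE_r\qquad\text{for all }k\ge0. \tag{5.2}$$
Next apply (5.1) at scale $2^kr$. By (1.4),
$$\mathfrak E_{2^kr}=(E_{2^kr}-L)+\sum_{l\ge1}2^{-l}(L-E_{2^{k+l}r}). \tag{5.3}$$
With $\kappa=C_1/(1+C_1)<1$ and $E_{2^kr}\le E_r$, it follows that
$$
F_k\le\kappa\sum_{l\ge1}2^{-l}F_{k+l}+CK\,2^kr\,E_r. \tag{5.4}
$$

Choose $\alpha\in(0,\frac12]$ so small that $\kappa'=\kappa\sum_{l\ge1}2^{-l(1-\alpha)}<1$. The number
$$A=\sup_{k\ge0}\,(2^kr)^{-\alpha}F_k$$
is finite by (5.2). Use (5.4) when $2^kr\le1$, and (5.2) when $2^kr>1$. This gives $A\le\kappa'A+CKE_r$, so $A\le CKE_r$.

Now (5.3) with $k=0$ yields
$$0\le\mathfrak E_r\le E_r-L+CKr^\alpha E_r .$$
Proposition 5 and (5.1) give the bounds for $\Theta_r$ and $\mathcal T_r$. ∎

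## 6. One time step

From now on $r=\tau$. Write $E^n=E_\tau(\chi^n)$, $u^n=\gamma_\tau*\chi^n$, and
$$
\mathcal D_n=\frac{\sqrt\pi}\tau\int_D|u^{n+1}-u^n|_\sigma^2 .
$$
The quantities $w,M,\nu,\theta,p,w_a$ refer to $\chi^n$.

We use the minimizing property of thresholding found in [3], with a deformation of the *previous* partition as competitor. Related expansions appear in [14].

**Lemma 9.** *We have $E^{n+1}-E^n+\mathcal D_n\le\lambda_n$. Moreover, let $B$ be a smooth vector field with $\|B\|_\infty+\|\nabla B\|_\infty+\varepsilon\|\nabla^2B\|_\infty\le K$, where $0<\varepsilon\le1$. For $h\le h_0(K)$,*
$$
E^{n+1}-E^n+\mathcal D_n\le\lambda_n+h\int_D\Big[w\operatorname{div}B+M:\big(\tfrac12B\otimes B-\nabla B\big)\Big]+C_K\,h\,\frac\tau\varepsilon\,E^n .
$$

*Proof.* Consider the symmetric bilinear form $(\chi,\chi')=\frac{\sqrt\pi}{2\tau}\int_D\chi'\cdot\sigma G_h*\chi$. By the semigroup property, $(\chi^{n+1}-\chi^n,\chi^{n+1}-\chi^n)=-\mathcal D_n$. So for every partition $\tilde\chi$,
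$$
E^{n+1}-E^n+\mathcal D_n=2(\chi^n,\chi^{n+1}-\chi^n)\le\lambda_n+2(\chi^n,\tilde\chi-\chi^n).
$$
The choice $\tilde\chi=\chi^n$ gives the first claim.

For the second, define $\tilde\chi(x+hB(x))=\chi^n(x)$. The map $x\mapsto x+hB(x)$ is a diffeomorphism for small $h$. A change of variables gives
$$
(\chi^n,\tilde\chi)=\int\exp\Big(\frac\tau{\sqrt2}\,z\cdot B(x)-\frac h4|B(x)|^2\Big)\det\big(\mathrm{Id}+h\nabla B(x)\big)\,d\nu .
$$
Expand, and bound the remainder by Lemma 4(b):
$$
2(\chi^n,\tilde\chi-\chi^n)=\int\Big[\sqrt2\,\tau\,z\cdot B+\frac h2\big((z\cdot B)^2-|B|^2\big)+2h\operatorname{div}B\Big]d\nu+O(\tau^3E^n).
$$
By the invariance of $\nu$,
$$
\sqrt2\,\tau\!\int z\cdot B\,d\nu=\frac\tau{\sqrt2}\int z\cdot\big(B(x)-B(x+\sqrt2\tau z)\big)d\nu=-h\!\int z\cdot(\nabla B)z\,d\nu+O(\tau^3E^n/\varepsilon).
$$
Therefore
$$
2(\chi^n,\tilde\chi-\chi^n)=h\int\Big[\operatorname{div}B+(z\otimes z-\mathrm{Id}):\big(\tfrac12B\otimes B-\nabla B\big)\Big]d\nu+O(\tau^3E^n/\varepsilon). \tag{6.1}
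$$

It remains to express these moments through $w$ and $M$. Write out the two convolutions in their definitions and use
$$\gamma_\tau(y-x)\,\gamma_\tau(y-x')=\gamma_{\sqrt2\tau}(x'-x)\;\gamma_{\tau/\sqrt2}\big(y-\tfrac{x+x'}2\big).$$
Substitute $x'=x+\sqrt2\tau z$ and $y=x+\tau(z+z')/\sqrt2$. For a bounded Lipschitz function $\zeta$, this gives
$$
\int_D\zeta w=\iint\zeta(y)\,\gamma(z')\,dz'\,d\nu,\qquad
\int_D\zeta M=\iint\zeta(y)\,(z+z')\otimes(z-z')\,\gamma(z')\,dz'\,d\nu .
$$
Replacing $\zeta(y)$ by $\zeta(x)$ costs $O(\tau\operatorname{Lip}(\zeta)E^n)$, by Lemma 4(b). The right-hand sides then become $\int\zeta\,d\nu$ and $\int\zeta\,(z\otimes z-\mathrm{Id})\,d\nu$. Inserting this in (6.1) finishes the proof. ∎

## 7. Proof of Theorem 1

Constants may now depend on the calibrated flow. Put $t_n=nh$. Subtracting $\xi_P$ from every $\xi_k$, we may assume $\xi_P=0$. On $\mathbb R^d$, this removes the infinite phase from all integrations by parts against $\xi$.

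### Step 1. Stability

Lemma 9 and $\delta\le1$ give
$$\max_nE^n+\sum_n\mathcal D_n\le C.$$
For partitions, $|\chi^{n+1}-\chi^n|\le|\chi^{n+1}-\chi^n|^2$. Comparing each partition with its convolution and using Lemma 4(c), we get
$$
\|u^{n+1}-u^n\|_{L^1}\le\|\chi^{n+1}-\chi^n\|_{L^1}\le C\tau(\mathcal D_n+E^n+E^{n+1})\le C\tau .
$$
Set $R_n=\int_D|u^{n+1}-u^n|^{7/4}$. Hölder's inequality gives
$$R_n\le\|u^{n+1}-u^n\|_{L^1}^{1/4}\,\|u^{n+1}-u^n\|_{L^2}^{3/2}\le C\tau\,\mathcal D_n^{3/4}.$$
A second application yields
$$
\sum_{n<N}R_n\le C\tau N^{1/4}\le C\sqrt\tau. \tag{7.1}
$$

### Step 2. Weights and mollification

Define $\vartheta_k(X_t(x),t)$ to be the signed distance from $x$ to $\partial\bar\Omega_k(0)$, negative inside and truncated to $[-1,1]$. The flow $X_t$ is bi-Lipschitz. So $\vartheta_k$ is Lipschitz, and by (C5),
$$
\partial_t\vartheta_k+B\cdot\nabla\vartheta_k=0,\qquad\bar\chi_k\vartheta_k=\min\{\vartheta_k,0\},\qquad|\vartheta_i|+|\vartheta_j|\le C\rho_{ij}\quad(i\ne j). \tag{7.2}
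$$
Moreover,
$$|\{|\vartheta_k(\cdot,t)|<s\}|\le Cs\qquad(0<s\le1). \tag{7.3}$$

Let $\varepsilon=\sqrt\tau$. A superscript $\varepsilon$ denotes spatial convolution with a standard mollifier supported in $\mathbb B_\varepsilon$. The fields $B^\varepsilon$, $\nabla B^\varepsilon$, $\xi_k^\varepsilon$, $\nabla\xi_k^\varepsilon$ and $\partial_t\xi_k^\varepsilon$ are uniformly bounded, and their spatial gradients are $O(1/\varepsilon)$. Put
$$f_k=\operatorname{div}\xi_k^\varepsilon-\vartheta_k,\qquad\dot\xi_k=\partial_t\xi_k^\varepsilon+(B^\varepsilon\cdot\nabla)\xi_k^\varepsilon .$$

If $a$ is bounded and $b$ is Lipschitz, then $|(ab)^\varepsilon-a^\varepsilon b^\varepsilon|\le2\varepsilon\|a\|_\infty\operatorname{Lip}(b)$. Also, $\rho_{ij}$ is 1-Lipschitz in $x$. Hence (C1)–(C4) and (7.2) imply, for all $i\neq j$ and almost every $t$,
$$
\begin{gathered}
|\xi^\varepsilon_{ij}|\le1,\qquad\rho_{ij}^2\le C\big(1-|\xi^\varepsilon_{ij}|+\varepsilon\big),\\
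\big|\dot\xi_{ij}+(\nabla B^\varepsilon)^T\xi^\varepsilon_{ij}\big|^2+\big|\xi^\varepsilon_{ij}\cdot\dot\xi_{ij}\big|+\big|B^\varepsilon\cdot\xi^\varepsilon_{ij}+f_{ij}\big|^2\le C(\rho_{ij}^2+\varepsilon).
\end{gathered} \tag{7.4}
$$

### Step 3. The error functional

Let $U^n=\psi^{(1)}(u^n)$, and define
$$
V_n(t)=\sum_k\int_D(U^n_k-\bar\chi_k(t))\,\vartheta_k(t)=\sum_k\int_D|U_k^n-\bar\chi_k(t)|\,|\vartheta_k(t)|,
$$
$$
H_n(t)=E^n-\sum_k\int_DU_k^n\operatorname{div}\xi_k^\varepsilon(t)+V_n(t)+C_2\tau^\alpha .
$$
Let $\Theta^n$ and $\mathcal T^n(t)$ denote $\Theta_\tau$ and $\mathcal T_\tau$ for the partition $\chi^n$ and the fields $\xi^\varepsilon(t)$. By Proposition 8 and (4.6), we can fix $C_2$ so that
$$
\tau^\alpha+V_n(t)+\Theta^n+\mathcal T^n(t)\le CH_n(t). \tag{7.5}
$$

By (7.2), the Lipschitz function $W_k=(U_k^n-\bar\chi_k)\vartheta_k$ satisfies $\partial_tW_k+B\cdot\nabla W_k=\vartheta_kB\cdot\nabla U^n_k$. Consequently,
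$$
H_n'(t)=\sum_k\int_D\nabla U_k^n\cdot\big(\partial_t\xi_k^\varepsilon+\vartheta_kB\big)+\sum_k\int_DW_k\operatorname{div}B. \tag{7.6}
$$
The last sum is at most $CV_n(t)$. Thus $H_n'\le C(1+H_n)$. Since $h\le\tau^\alpha\le CH_n(t_n)$, we obtain
$$
H_n(t)\le CH_n(t_n)\qquad\text{for }t\in[t_n,t_{n+1}]. \tag{7.7}
$$

### Step 4. The increment

By definition,
$$
H_{n+1}(t_{n+1})-H_n(t_{n+1})=E^{n+1}-E^n-\int_D(U^{n+1}-U^n)\cdot f(t_{n+1}).
$$
Since $\psi^{(1)}\in C^{1,3/4}$, Taylor's formula and (4.10) give
$$
-\int_D(U^{n+1}-U^n)\cdot f(t_{n+1})\le\mathcal D_n+\frac h2\int_Dw_1f_{ij}(t_{n+1})^2+Ch\Theta^n+CR_n .
$$
For $t\in[t_n,t_{n+1}]$ we have $|f(t_{n+1})-f(t)|\le Ch/\varepsilon\le C\varepsilon$.

Apply Lemma 9 with the field $B^\varepsilon(t)$ and average over $t\in[t_n,t_{n+1}]$. The terms $\mathcal D_n$ cancel. Then add the time integral of (7.6). Replacing $B$ by $B^\varepsilon$ in its first sum costs $O(\varepsilon)$ per unit time, by (4.6). Since $\tau/\varepsilon=\varepsilon$, the result is
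$$
H_{n+1}(t_{n+1})-H_n(t_n)\le\lambda_n+CR_n+\int_{t_n}^{t_{n+1}}\Big[\int_DJ+C\big(V_n+\Theta^n+\varepsilon\big)\Big]dt, \tag{7.8}
$$
where
$$
J=w\operatorname{div}B^\varepsilon+M:\big(\tfrac12B^\varepsilon\otimes B^\varepsilon-\nabla B^\varepsilon\big)+\tfrac12w_1f_{ij}^2+\sum_k\nabla U^n_k\cdot\big(\partial_t\xi_k^\varepsilon+\vartheta_kB^\varepsilon\big).
$$

### Step 5. Completing the squares

In this step we drop the superscripts $\varepsilon$ and $n$. The algebra follows the sharp-interface computations of [6, 11].

The fields
$$
Y_k=B\operatorname{div}\xi_k+(\nabla B)\xi_k-\xi_k\operatorname{div}B-(B\cdot\nabla)\xi_k
$$
are divergences of the antisymmetric matrices $B\otimes\xi_k-\xi_k\otimes B$. So they are divergence free, and $\int_D\nabla U_k\cdot Y_k=0$. Integration by parts and (4.6) also give
$$
\Big|\int_D\nabla\big(\psi_k^{(0)}(u)-U_k\big)\cdot\xi_k\operatorname{div}B\Big|\le C\tau/\varepsilon=C\varepsilon .
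$$
For each $k$, subtract the first of these integrands from $J$ and add the second. Then $\int_DJ\le\int_D\tilde J+C\varepsilon$, where
$$
\begin{aligned}
\tilde J={}&\Big(w+\sum_k\xi_k\cdot\nabla\psi^{(0)}_k(u)\Big)\operatorname{div}B+M:\big(\tfrac12B\otimes B-\nabla B\big)+\tfrac12w_1f_{ij}^2\\
&+\sum_k\nabla U_k\cdot\big(\dot\xi_k-(\nabla B)\xi_k-f_kB\big).
\end{aligned}
$$
Abbreviate $\xi=\xi_{ij}$, $\dot\xi=\dot\xi_{ij}$ and $f=f_{ij}$ for the active pair. Lemma 7 gives
$$
\tilde J=w_0(1-\xi\cdot p)\operatorname{div}B+w_1Q+O(\theta/\tau),
$$
with
$$
\begin{aligned}
Q&=\tfrac12(B\cdot p)^2-p\cdot(\nabla B)p+\tfrac12f^2-p\cdot\dot\xi+p\cdot(\nabla B)\xi+f\,B\cdot p\\
&=\tfrac12\big(B\cdot(p-\xi)+B\cdot\xi+f\big)^2-(p-\xi)\cdot(\nabla B)(p-\xi)\\
&\qquad-(p-\xi)\cdot\big(\dot\xi+(\nabla B)^T\xi\big)-\xi\cdot\dot\xi .
\end{aligned}
$$
By (7.4), $Q\le C(|p-\xi|^2+1-|\xi|+\varepsilon)$. Since $|p|\le1$ and $|\xi|\le1$,
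$$|p-\xi|^2\le2(1-\xi\cdot p),\qquad1-|\xi|\le1-\xi\cdot p .$$
Using (4.7), we conclude that
$$
\int_DJ\le C\big(\mathcal T^n(t)+\Theta^n+\varepsilon\big). \tag{7.9}
$$

### Step 6. Conclusion

We have $\varepsilon\le\tau^\alpha$. So (7.5) and (7.7)–(7.9) combine to
$$
H_{n+1}(t_{n+1})\le(1+Ch)H_n(t_n)+\lambda_n+CR_n .
$$
The discrete Gronwall inequality and (7.1) give
$$
\max_{n\le N}H_n(t_n)\le C\big(H_0(0)+\delta+\tau^\alpha\big). \tag{7.10}
$$

Return to the unmollified fields. By (C1) and the divergence theorem,
$$\sum_k\int_D\bar\chi_k(t)\operatorname{div}\xi_k(t)=E(\bar\chi(t)).$$
By (4.6), $\int_DU^n_k\operatorname{div}(\xi_k^\varepsilon-\xi_k)=O(\varepsilon)$ and $\|U^n-\chi^n\|_{L^1}\le C\tau$. Hence
$$
\Big|H_n(t_n)-\big(E^n-E(\bar\chi(t_n))\big)\Big|\le C\|\chi^n-\bar\chi(t_n)\|_{L^1}+C\tau^\alpha. \tag{7.11}
$$

Put $\mu=(\delta+\tau^\alpha)/2\le1$. For $n=0$, (7.11) gives $H_0(0)\le C\mu$. By (7.10) and (7.5), both $H_n(t_n)$ and $V_n(t_n)$ lie in $[0,C\mu]$ for all $n\le N$.

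Split $D$ according to whether $|\vartheta_k|<\sqrt\mu$, and use (7.3):
$$
\|\chi^n-\bar\chi(t_n)\|_{L^1}\le C\tau+C\sqrt\mu+\frac{V_n(t_n)}{\sqrt\mu}\le C\sqrt\mu .
$$
Then (7.11) gives $|E^n-E(\bar\chi(t_n))|\le C\sqrt\mu$. This proves (1.3) with $\beta=\alpha/4$.

Finally, for the scheme (1.2) with $\chi^0=\bar\chi(0)$, all $\lambda_n$ vanish, and Lemma 4(d) gives $\delta=0$. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* The edge lengths of a nondegenerate simplex satisfy the strict triangle inequality. By Schoenberg's theorem [18], the distance matrix of distinct Euclidean points is negative definite on vectors with zero sum. So (1.1) holds.

We use the following existence results: [6, Proposition 6 and Lemma 7] in the plane, and [10, Theorem 1] for double bubbles. For the flows in the statement, they provide:

1. fields $\xi_k$ and $B$ with the regularity required in our definition that satisfy (C1)–(C4);
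2. Lipschitz weights $\hat\vartheta_k$ that are negative in $\bar\Omega_k(t)$, zero on its boundary and positive outside, and that satisfy $|\partial_t\hat\vartheta_k+B\cdot\nabla\hat\vartheta_k|\le C|\hat\vartheta_k|$.

By Gronwall's inequality, $|\hat\vartheta_k|$ changes by at most a factor $e^{CT}$ along almost every trajectory of $B$. By continuity, the same holds along every trajectory. So the sign of $\hat\vartheta_k$ is preserved, which is (C5).

The initial interfaces consist of finitely many compact $C^1$ hypersurfaces with boundary. This gives the required bound on their neighborhoods. Label the unbounded phase $P$ and apply Theorem 1. ∎

*Proof of Corollary 3.* The bound on neighborhoods of the initial interfaces gives $\|\chi^0-\bar\chi(0)\|_{L^1}\le C\ell$. The functional $E_\tau$ is $C/\tau$-Lipschitz on partitions in $L^1$. So Lemma 4(d) gives $E^0\le E(\bar\chi(0))+C\ell/\tau$.

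Let $x$ lie in a grid cube $\mathcal Q$. The integrand defining $\lambda_n$ at $x$ is at most $C\ell\sup_{\mathcal Q}|\nabla\varphi^n|$. Write
$$\nabla\varphi^n(y)=\int\sigma\big(\chi^n(y')-\chi^n(x)\big)\otimes\nabla G_h(y-y')\,dy'.$$
Since $\ell\le\tau$, this shows that
$$
\sup_{\mathcal Q}|\nabla\varphi^n|\le\frac C\tau\int e^{C|z|}\gamma(z)\,\sigma(x,x+\sqrt2\tau z)\,dz .
$$
Lemma 4(b) now gives $\lambda_n\le C(\ell/\tau)E^n$. By Lemma 9, $E^{n+1}\le(1+C\ell/\tau)E^n$. So the energies remain bounded for $n\le N$ when $\ell\le h^{3/2}$. Therefore $\delta\le C\ell h^{-3/2}$, and Theorem 1 applies. ∎
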